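\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\F{\mathbb{F}}
\newcommand\PP{\mathbb{P}}
\newcommand\E{\mathbb{E}}
\newcommand\HH{\mathbb{H}}
\newcommand\II{\mathbb{I}}
\newcommand\LL{\mathbb{L}}
\newcommand\cO{\mathcal{O}}
\newcommand\cS{\mathcal{S}}
\newcommand\cE{\mathcal{E}}
\newcommand\cD{\mathcal{D}}
\newcommand\cF{\mathcal{F}}
\newcommand\cK{\mathcal{K}}
\newcommand\cP{\mathcal{P}}
\newcommand\cR{\mathcal{R}}
\newcommand\bA{\mathbf{A}}
\newcommand\fh{\mathfrak{h}}
\newcommand\fq{\mathfrak{q}}
\newcommand\eps{\varepsilon}
\newcommand\tO{\widetilde{O}}
\newcommand\tA{\widetilde{A}}
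\DeclareMathOperator{\Bx}{Box}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\Nm}{Nm}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Singularity of discrete random symmetric matrices]{The singularity probability of every discrete random symmetric matrix has a complete asymptotic expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an $n\times n$ symmetric matrix whose entries on and above the diagonal are independent copies of an arbitrary non-constant real random variable with finite support. We show that
\[ \PP(\det(A)=0)\sim\sum_{i\geq1}P_i(n)\lambda_i^n \]
to all orders, with explicit polynomials $P_i$ and rates $\lambda_i\downarrow0$. The same holds for the adjacency matrix of $G(n,p)$. The main step is to show that a null vector with at least $s$ non-zero coordinates exists with probability at most $(Cs^{-r/2})^n$ for large $n$, where $r$ is the affine dimension of the support over $\Q$. The exponent $r/2$ is optimal.
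\end{abstract}

\maketitle

\section{Introduction}

Consider first an $n\times n$ matrix with independent, identically distributed discrete entries. The cheapest ways for it to be singular are local: a row vanishes, two rows are proportional, a few rows satisfy a linear relation. Much work has gone into showing that nothing else matters. After Koml\'os \cite{Kom} proved that singularity is unlikely, Kahn, Koml\'os and Szemer\'edi \cite{KKS} gave an exponential bound for random signs, and Tikhomirov \cite{Tik} found the correct rate. The leading term was determined by Jain, Sah and Sawhney \cite{JSS} for non-uniform laws of finite support, and by Hu, Song and Wu \cite{HSW} for signs. Arratia and DeSalvo \cite{AD} conjectured that, for signs, short relations determine the probability to \emph{every} exponential order.

For symmetric sign matrices, Costello, Tao and Vu \cite{CTV} showed that the singularity probability tends to zero. Following the improvements in \cite{Ngu,Ver,FJ,CMMM}, Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS} proved that
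\begin{equation}\label{eq:CJMS}\PP(\det(A)=0)\leq e^{-cn}.\end{equation}
Liang, Yu and Yu \cite{LYY} extended \eqref{eq:CJMS} to general independent entries. Two preprints of OpenAI \cite{OA1,OA2} determine the probability up to a factor $e^{o(n)}$ for uniform and for biased signs.\footnote{The bibliography of \cite{Shen} also lists a manuscript on symmetric and alternating matrices with finite complex support, which we have not been able to consult.}

In this paper we determine the probability to every exponential order, for every real law of finite support. Throughout, $\xi$ is a non-constant real random variable with finite support $\cS$, and $\zeta$ takes finitely many values, each of them a rational affine combination of points of $\cS$. The symmetric $n\times n$ matrix $A$ has independent copies of $\xi$ above the diagonal and of $\zeta$ on it. Thus we may always take $\zeta$ to have the law of $\xi$, and the adjacency matrix of $G(n,p)$ is also included.

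\begin{theorem}\label{thm:main}
There are numbers $1>\lambda_1>\lambda_2>\cdots$ tending to $0$ and polynomials $P_1,P_2,\ldots$, depending only on $\xi$ and $\zeta$, such that for every fixed $m$
\[ \PP(\det(A)=0)=\sum_{i=1}^mP_i(n)\lambda_i^n+O\big(n^{C_m}\lambda_{m+1}^n\big). \]
\end{theorem}

Each $P_i$ is given by the finite formula \eqref{eq:Pi}, and some of them may vanish. The first terms give the symmetric analogue of the results of \cite{JSS,HSW}.

\begin{corollary}\label{cor:lead}
Let $q=\sum_x\PP(\xi=x)^2$ and $\varkappa=\sum_\lambda\PP(\zeta=\lambda\xi,\ \xi=\lambda\zeta')$, where $\zeta'$ is an independent copy of $\zeta$ and the sum is over those $\lambda\in\{-1,1\}$ for which $\lambda\xi$ has the law of $\xi$. Then for some $\eps>0$
\[ \PP(\det(A)=0)=n\,\PP(\zeta=0)\,\PP(\xi=0)^{n-1}+\varkappa\binom n2q^{n-2}+O\big((q-\eps)^n\big). \]
\end{corollary}

In the setting of \eqref{eq:CJMS} the main term is $n(n-1)2^{-n}$. For $G(n,p)$ it is
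\[ n(1-p)^{n-1}+\binom n2(1-p)\big(p^2+(1-p)^2\big)^{n-2}. \]

These results come from an estimate for long relations. Let $s(A)$ be the largest number of non-zero coordinates of a vector in $\ker A$, and let $r$ be the dimension of the $\Q$-span of $\cS-\cS$.

\begin{theorem}\label{thm:support}
There is $C=C(\xi,\zeta)$ such that for every $s\geq1$ and all $n\geq n_0(\xi,\zeta,s)$
\begin{equation}\label{eq:support}\PP(s(A)\geq s)\leq\big(Cs^{-r/2}\big)^n.\end{equation}
If the values of $\xi$ are algebraic, then \eqref{eq:support} holds for all $1\leq s\leq n$.
\end{theorem}

For example, the bound is $(C/\sqrt s)^n$ for rational entries and $(C/s)^n$ for entries in $\{0,1,\sqrt2\}$. It is sharp up to the value of $C$ when $s\leq\sqrt n$ and $\zeta$ takes values in $\cS$. Indeed, we may take $s$ even and let $v=(1,-1,\ldots,1,-1,0,\ldots,0)$ have $s$ non-zero coordinates. The leading $s\times s$ block of $A$ is constant with probability at least $c^{s^2}$, and each other row is orthogonal to $v$ with probability at least $cs^{-r/2}$.

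Our method needs the entries to have small arithmetic height. For this reason we do not treat laws of infinite support, and for transcendental values we prove \eqref{eq:support} only for fixed $s$.

\subsection{Proof sketch}
A specialization argument reduces us to entries in a number field. Null vectors of small height can then be counted. The difficulty lies with the remaining null vectors. Exposing one row gains at most a factor $e^{-O(n)}$, and we need $n^{-cn}$.

We therefore condition on the event $\cE$ that such a null vector exists, write $\PP(\cE)=e^{-\Delta}$, and prove a lower bound on $\Delta$ using entropy. To a set $K$ of indices we attach its \emph{boundary data} $L_K$, a version of the Schur complement onto $K$. Adding an index $i$ to $K$ amounts to specifying one point $\gamma_i$ in a set of size $n^{O(n)}$. The key step is to show that $\gamma_i$ is almost uniform on this set, even given $\cE$ and $L_K$. The reason is that a new column of $A$ acts as a sum of many of the $\gamma_i$ before it is added to the matrix, and as a single $\gamma_i$ afterwards. Since the entropy of the boundary data cannot grow forever, such sums have barely more entropy than one summand, and this forces uniformity.

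We then resample some small blocks of $A$, staying inside $\cE$. The new entries carry at most $\Delta$ units of information about $A$. On the other hand, the singularity of the resampled matrix is an equation in a few of the $\gamma_i$. We show that at most a proportion $(C/\sqrt n)^{Dn}$ of all tuples solve it, where $D$ is the degree of the field. Hence $\Delta\geq\frac D2n\log n-O(n)$.

Several ingredients are borrowed. We use Hal\'asz's Fourier method \cite{Hal}, dissociated sets as in Tao and Vu \cite{TV}, the entropic sumset calculus of Ruzsa \cite{Ruz} and Tao \cite{Tao}, binary expansions as in Bukh \cite{Bukh}, and the observation that conditioning on a few exchangeable coordinates nearly decouples the others \cite{Mon}. Invariant factors are followed along a chain of principal minors in \cite{OA1} as well, with a different potential. We use no result of that paper.

\subsection{Remarks on presentation}
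Section~\ref{sec:structured} treats null vectors of small height. Sections~\ref{sec:height} and~\ref{sec:wide} count solutions of the equation just mentioned, and Sections~\ref{sec:boundary} and~\ref{sec:entropy} prove the uniformity statement. The last two parts are combined in Section~\ref{sec:unstructured}, and the main results are deduced in Section~\ref{sec:proofs}.

\section{Central definitions}\label{sec:defs}

Until Section~\ref{sec:proofs} the values of $\xi$ are algebraic, and we make the following normalization.

\begin{fact}\label{fact:normal}
In bounding $\PP(s(A)\geq s)$, we may assume that the entries of $A$ lie in the ring of integers $\cO$ of a number field $\F\subset\R$, that $\cS-\cS$ generates $\F$, and that $\cS$ contains two points $a_0,a_0+w$ with $w$ a positive integer. In particular $D:=[\F:\Q]\geq r$.
\end{fact}
\begin{proof}
Rescale so that $a_0,a_0+1\in\cS$, and let $\F=\Q(\cS-\cS)$. Then $A'=A-a_0\mathbf 1\mathbf 1^T$ has entries in $\F$. Suppose $Av=0$ and $\mathbf 1\cdot v\neq0$. Then $\mathbf 1=A'x$ for some $x\in\F^n$, and $\mathbf 1\cdot v=x\cdot A'v=-a_0(\mathbf 1\cdot v)(\mathbf 1\cdot x)$, so $a_0\in\F$. Thus if $a_0\notin\F$ we have $\ker A\subseteq\ker A'$, and we replace $A$ by $A'$. Now clear denominators.
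\end{proof}

A $\Z$-basis of $\cO$ identifies $\F_\R=\F\otimes\R$ with $\R^D$. This defines volumes and the Euclidean norm $|\cdot|$ on $\F_\R^N$. The product $x\cdot y$ is always bilinear. We write $\Bx(X)\subset\F_\R$ for the set of points of modulus at most $X$ in every archimedean completion.

For a place $\nu$ of $\F$, let $|\cdot|_\nu$ be the normalized absolute value. It is the square of the modulus at a complex place, and $\prod_\nu|x|_\nu=1$ for $x\in\F^\times$. On $\F_\nu^N$, let $\|\cdot\|_\nu$ be the maximum norm if $\nu$ is finite, and the Euclidean norm to the power $[\F_\nu:\R]$ otherwise. For an $N\times N$ matrix $M$ over $\cO$ there are isometries $U,V$ of $\F_\nu^N$ with
\begin{equation}\label{eq:svd}UMV=\operatorname{diag}(\sigma_1,\ldots,\sigma_N),\qquad|\sigma_1|_\nu\leq\cdots\leq|\sigma_N|_\nu.\end{equation}
We call the $\sigma_l$ the \emph{singular values} of $M$ at $\nu$, and define the \emph{heights}
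\[ H_i(M):=\prod_\nu\prod_{l>i}|\sigma_l|_\nu. \]
The factor at $\nu$ is the largest absolute value of a minor of order $N-i$ of $U'MV'$, over all isometries $U',V'$. So $H_i(M)>0$ exactly when $M$ has corank at most $i$. If $M$ is invertible, then $H_1(M)=\prod_\nu|\sigma_1|_\nu^{-1}$.

Given elements $x_1,\ldots,x_N$ of an $\cO$-module, call $I\subseteq[N]$ \emph{dissociated} if no non-trivial combination of $(x_i)_{i\in I}$ with coefficients in $\{-1,0,1\}$ vanishes. If $I$ is maximal, then
\begin{equation}\label{eq:D1}x=Px_I,\qquad P\in\{-1,0,1\}^{N\times I},\qquad P_{I\times I}=\mathrm{Id}.\end{equation}
If $I$ is dissociated for $(wx_i)$ and the $\xi_i$ are independent copies of $\xi$, then
\begin{equation}\label{eq:D2}\max_y\PP\Big(\sum_i\xi_ix_i=y\Big)\leq e^{-c|I|}.\end{equation}
Indeed, each $\xi_i$ is with constant probability a fair choice between $a_0$ and $a_0+w$. Given everything else, at most one outcome of the fair choices made in $I$ produces $y$.

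We shall need the following corank bound.

\begin{theorem}[{\cite[Theorem 1.1]{LYY}}]\label{thm:LYY}
For each $p<1$ there is $c>0$ with the following property. Let $M$ be a real symmetric $N\times N$ matrix whose entries above the diagonal are independent, have atoms of mass at most $p$, and are independent of the diagonal. Then $M$ has corank at least $l$ with probability at most $2e^{-cNl}$, for $1\leq l\leq N$.
\end{theorem}

\subsection{Constants and parameters}
We take $n$ large and allow constants to depend on $\xi$ and $\zeta$. We fix
\[ \beta=\lceil\log^4n\rceil,\qquad j=3\beta+1,\qquad b=\lceil n^{0.7}\rceil,\qquad k=\lfloor n^{0.9}\rfloor. \]
The notation $\tO$ hides powers of $\log n$. The letter $Q$ denotes a quantity $\exp(\tO(1))$ that may change from line to line, so $Q^{k}=e^{o(n)}$. An equation $x=n^{O(\rho)}y$ is a two-sided estimate. We write $\HH$ for entropy and $\II$ for mutual information.

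\section{Null vectors of small height}\label{sec:structured}

\begin{lemma}\label{lem:structured}
For $1\leq s\leq n$, the probability that $A$ has a null vector $v\in\cO^n$ with $|v|\leq\exp(n^{0.4})$ and exactly $s$ non-zero coordinates is at most $(C_1s^{-r/2})^n\exp(O(n^{0.8}))$. Here $C_1$ depends only on $r$ and the smallest atom of $\xi$.
\end{lemma}

Let $\chi$ equal $0$ with probability $1/2$, and otherwise be the difference of two independent copies of $\xi$. Given $v$, let $f_i$ be the law of $\sum_{l\leq i}\chi_lv_l$ and put $\rho_i=f_i(0)$. The Fourier transform of $\chi v_l$ is $(1+|\varphi|^2)/2\geq|\varphi|$, where $\varphi$ is that of $\xi v_l$. Hence $\rho_i$ is the largest atom of $f_i$, and it bounds every atom of $\sum_{l\leq i}\xi_lv_l$. Exposing the rows of $A$ from last to first gives
\begin{equation}\label{eq:rows}\PP(Av=0)\leq\rho_0\rho_1\cdots\rho_{n-1}.\end{equation}
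If $n_i$ of $v_1,\ldots,v_i$ are non-zero, H\"older's inequality on the Fourier side gives
\begin{equation}\label{eq:halasz}\rho_i\leq\PP(\chi_1+\cdots+\chi_{n_i}=0)\leq C(1+n_i)^{-r/2}.\end{equation}
Set $\|x\|_i^2=1-f_i(x)/\rho_i$. This is half the mean of $|1-\theta(x)|^2$ over characters $\theta$ with density $\widehat f_i/\rho_i$, so $\|\cdot\|_i$ is subadditive. With $N_i(x)^2=\E\|\chi x\|_i^2$ we have
\begin{equation}\label{eq:rhostep}\rho_{i+1}=\rho_i\big(1-N_i(v_{i+1})^2\big).\end{equation}

\begin{fact}\label{fact:ball}
There is $c_0>0$ such that, for $0<\eps\leq c_0$, at most $C\eps^r/\rho_i$ non-zero $x\in\cO$ satisfy $N_i(x)\leq\eps$.
\end{fact}
\begin{proof}
Suppose there is such an $x$. Let $X$ be the set of all products $\alpha x$ with $\alpha\in\cS-\cS$ and $N_i(x)\leq\eps$. For $l=\lfloor c/\eps\rfloor$ the $l$-fold sumset $lX$ lies in $\{\|\cdot\|_i\leq1/2\}$, so $|lX|\leq4/(3\rho_i)$.

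We bound $|lX|$ from below as in \cite{MR}. The set $X$ has affine dimension at least $r$ over $\Q$, so some linear map sends it injectively to a full-dimensional subset of $\Q^r$. That set has a triangulation with at least $|X|-r\geq|X|/(r+1)$ simplices. The $l$th dilate of each simplex has $\binom{l-1}r$ interior points that are sums of $l$ vertices. Hence $|lX|\geq c\,l^r|X|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:structured}]
Let the event have probability $e^{-\Delta}$. Condition on it and choose $v$ uniformly among the null vectors in question. The coordinates of $v$ are exchangeable. By \eqref{eq:rows}, each value of $v$ has probability at most $e^\Delta\prod_{i<n}\rho_i$, so
\begin{equation}\label{eq:first}-\Delta\leq\HH(v)+\sum_{i<n}\E\log\rho_i.\end{equation}
Put $e_t=\E N_t(v_{t+1})^2$ and $\eps_t=(1+st/n)^{-1/2}$. Given $v_1,\ldots,v_t$, we weight the possible values $x$ of a later coordinate. Give $0$ weight $1$. Give $x\neq0$ weight $\rho_t\eps_t^{-r}\exp(-N_t(x)^2/4\eps_t^2)$ if $N_t(x)\leq c_0$. Spread weight $1$ evenly over the remaining values, of which there are $\exp(O(n^{0.4}))$. By Fact~\ref{fact:ball} the total weight is at most $C$. Also $\E\log_+(\rho_t\eps_t^{-r})\leq C$ by \eqref{eq:halasz}, since $n_t$ is hypergeometric with mean $st/n$. Gibbs' inequality and exchangeability now give, for $i\geq t$,
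\begin{equation}\label{eq:code}\HH(v_{i+1}\mid v_1,\ldots,v_t)\leq\E\log(\eps_t^r/\rho_t)+\tfrac14(t+1)e_t+O(n^{0.4})e_t+C.\end{equation}
We use this with $t=\lfloor i/2\rfloor$, so each $t\leq(n-1)/2$ is used at most twice. By \eqref{eq:rhostep},
\[ \sum_{i<n}\E\log\frac{\rho_i}{\rho_{\lfloor i/2\rfloor}}\leq-\sum_{i<n}\ \sum_{\lfloor i/2\rfloor\leq t<i}e_t\leq-\frac12\sum_{t\leq(n-1)/2}(t+1)e_t, \]
which cancels the second terms in \eqref{eq:code}. Moreover $\sum_te_t\leq\E\log(1/\rho_n)=O(n^{0.4})$, as $f_n$ has $\exp(O(n^{0.4}))$ atoms. Since $\eps_{\lfloor i/2\rfloor}^{-2}\geq s(i+1)/2n$, inequality \eqref{eq:first} becomes $-\Delta\leq-\frac r2n\log s+Cn+O(n^{0.8})$.
\end{proof}

\section{Heights I: random matrices}\label{sec:height}

In this section we show that $H_\beta$ is almost always of the largest possible order. Let $A_m$ be the leading $m\times m$ block of $A$.

\begin{lemma}\label{lem:height}
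Fix a positive integer $t$ and let $m=n-j$. Let $B$ be a symmetric $m\times m$ matrix over $\cO$ with entries of norm $O(1)$. Then
\[ \PP\big(H_\beta(tA_m+B)<(c\sqrt n)^{Dn}\big)\leq\exp(-cn\log^3n). \]
\end{lemma}

We first describe the effect of one new row and column. Let $M$ be symmetric of order $N$, let $y\in\cO^N$ and let $E\subseteq[N]$. In the notation of \eqref{eq:svd}, put
\[ \alpha_{E,\nu}(y)=\max\Big\{\|(Uy)_E\|_\nu,\ \max_{l\in E}|\sigma_l|_\nu\Big\},\qquad\alpha_E=\prod_\nu\alpha_{E,\nu}. \]
Define $\alpha'_E$ likewise with $V^T$ in place of $U$. As $M$ is symmetric, $V^TMU^T$ is the same diagonal matrix, so every estimate for $\alpha$ also holds for $\alpha'$.

\begin{lemma}\label{lem:step}
Let $M'=\left[\begin{smallmatrix}M&y\\y^T&*\end{smallmatrix}\right]$ have entries in $\cO$, and let $1\leq i<N$. If $E_1,E_2\subset[i+1]$ are disjoint and non-empty, then $H_i(M')\geq H_{i+1}(M)\,\alpha_{E_1}(y)\,\alpha'_{E_2}(y)$.
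\end{lemma}
\begin{proof}
Fix $\nu$ and diagonalize the block $M$. The rows in $E_1$ are now supported on the columns in $E_1\cup\{N+1\}$. Using isometries on these rows and columns, we arrange that one of the rows has a single non-zero entry, of absolute value at least $\alpha_{E_1,\nu}$. We do the same for the columns in $E_2$ and the rows in $E_2\cup\{N+1\}$, which does not disturb that row. Take the minor through these two entries and the diagonal positions $i+2,\ldots,N$. It has order $N+1-i$ and absolute value at least $\alpha_{E_1,\nu}\alpha'_{E_2,\nu}\prod_{l>i+1}|\sigma_l|_\nu$.
\end{proof}

\begin{claim}\label{claim:tail}
Let $M$ be symmetric of order $N\leq n$, with entries in $\cO$ of norm $O(1)$. Let $|E|=g\geq\beta/4$ and suppose that $M$ has corank at most $g/2$. Let $y$ be $t(\xi_1,\ldots,\xi_N)$ plus a fixed vector of $\cO^N$. Then for $x\geq C$,
\[ \PP\big(\alpha_E(y)\leq e^{-x}g^{D/2}\big)\leq\exp(-c\beta x/\log n). \]
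\end{claim}
\begin{proof}
It suffices to treat the finite places together and each infinite place separately. At each place let $X$ be the transpose of the rows of $U$ indexed by $E$.

The product over the finite places is $1/\Nm\fq$ for an ideal $\fq$. A given $\fq$ can occur only if $MX\equiv0$ and $X^Ty\equiv0$ modulo $\fq$. Here we view $X$ as a matrix over $\cO/\fq$, of rank $g$ modulo each prime factor of $\fq$. Let $I$ be a maximal dissociated set of rows of $twX$. By \eqref{eq:D2}, $\fq$ occurs with probability at most $e^{-c|I|}$. By \eqref{eq:D1}, $X\equiv PX_I$ modulo $\fq'=\fq/(\fq,tw)$. Thus $(MP)X_I\equiv0$, and $MP$ has $g$ singular values divisible by $\fq'$ at each finite place. The kernel of $MP$ has dimension at most $g/2$, so a non-zero minor of maximal order is divisible by $(\fq')^{\lceil g/2\rceil}$. Its norm is at most $n^{O(|I|)}$. Hence $|I|\geq cg\log(\Nm\fq)/\log n$ once $\Nm\fq\geq C$. There are $O(T)$ ideals of norm at most $T$, so we may sum over $\fq$.

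At an infinite place we use ordinary Euclidean norms. The function $|X^Ty|$ is convex and $1$-Lipschitz, and has mean square at least $cg$. By Talagrand's inequality \cite{Tal}, it is below $c'\sqrt g$ with probability at most $e^{-c'g}$. This suffices for $x=O(\log n)$.

For larger $x$ we must bound $\PP(|X^Ty|\leq\eps)$, where $\|MX\|\leq\eps\leq n^{-C}$. Let $I$ be maximal such that every non-trivial $\{-1,0,1\}$-combination of the rows of $X_I$ has norm above $2\eps$. As in \eqref{eq:D1} and \eqref{eq:D2}, the probability is at most $e^{-c|I|}$, and $\|X-PX_I\|\leq2\eps\sqrt n$. So the least singular value of $X_I$ is at least $1/2n$, and $MP$ has $g$ singular values below $\eps n^{O(1)}\leq\sqrt\eps$. The product formula for a non-zero minor of maximal order gives $1\leq\eps^{g/4}n^{O(|I|)}$. Hence $|I|\geq cg\log(1/\eps)/\log n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:height}]
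Let $M_N$ be the leading $N\times N$ block of $tA_m+B$, and let $N_0=\lfloor(m+\beta)/2\rfloor$. By Theorem~\ref{thm:LYY}, all $M_N$ with $N\geq N_0$ have corank at most $\beta/8$, except with probability $e^{-cn\beta}$.

We start from $H_{N_0}(M_{N_0})=1$. Lemma~\ref{lem:step} takes us from $H_{i+1}(M_N)$ to $H_i(M_{N+1})$, where $N+i+1=2N_0$, using two sets of size $g_N=\lfloor(i+1)/2\rfloor$. Write $\alpha_{E_1}\alpha'_{E_2}=g_N^De^{-x_N}$, but put $x_N=0$ if $M_N$ has corank above $\beta/8$. Claim~\ref{claim:tail} gives $\E(e^{\theta x_N}\mid M_N)\leq e^{C\theta}$ for $\theta=c\beta/\log n$. Hence $\sum x_N\leq(C+1)n$ except with probability $e^{-\theta n}$. Finally $\prod g_N\geq(c\sqrt n)^n$, the process ends at $i\in\{\beta-1,\beta\}$, and $H_\beta\geq n^{-O(1)}H_{\beta-1}$.
\end{proof}

\section{Heights II: adding wide columns}\label{sec:wide}

We now show that a matrix of large height is rarely made singular by adding $j$ columns drawn from wide boxes. Put $X_a=4^jn^{4\min\{a,j-1\}}$ for $a\in[j]$.

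\begin{lemma}\label{lem:wide}
Fix a positive integer $t$. Let $M_0$ be symmetric of order $m=n-j$, with entries in $\cO$ of norm $O(1)$ and $H_\beta(M_0)\geq(c\sqrt n)^{Dn}$. Let $F\subseteq[m]$ with $|F|\geq m-k$, and fix $h_1,\ldots,h_j\in(\cO\cap\Bx(X_1))^F$. Let $y_a$ be uniform in $(\cO\cap\Bx(X_a))^F$, independently for $a\in[j]$.

Then with probability at least $1-(C/\sqrt n)^{Dn}$ there is no symmetric matrix $M_j$ over $\cO$, of order $m+j$ and with entries of norm at most $Q$, such that
\begin{enumerate}
\item its leading block of order $m$ is $M_0$, and its column $m+a$ equals $h_a+ty_a$ on $F$;
\item its leading blocks $M_a$ of order $m+a$ are invertible for $\beta\leq a\leq j-2$, but $\det M_j=0$.
\end{enumerate}
\end{lemma}

Let $n_a=(1+o(1))\vol(\Bx(X_a))^{|F|}$ be the number of choices for $y_a$. Each term of $\det M_a$ has at most $2j$ factors from outside $M_0$, so $|\Nm\det M_a|\leq n^{O(n)}$. By the divisor bound, a non-zero $\det M_a$ therefore has at most $C^n$ ideal divisors. By the product formula, the singular values of an invertible $M_a$ at the infinite places are at least $Q^{-n}$. Below, an \emph{extension} is one that respects (1) and the bound on the entries.

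\begin{claim}\label{claim:one}
Let $M=M_a$ be invertible, where $a\leq j-3$, and let $1\leq i<2\beta$. Summing over extensions,
\[ \sum_{M_{a+1}}\frac1{H_i(M_{a+1})}\leq\frac{n_{a+1}}{H_{i+1}(M)}\cdot\begin{cases}Q^k&\text{if }i\geq3,\\C^n&\text{if }i\leq2.\end{cases} \]
\end{claim}
\begin{proof}
Let $N=m+a$. Take $E_1=\{1,2\}$ and $E_2=\{3,4\}$ if $i\geq3$, and $E_1=\{1\}$ and $E_2=\{2\}$ otherwise. Apply Lemma~\ref{lem:step} to both orderings of these sets, take the geometric mean, and use Cauchy--Schwarz. The new diagonal entry has at most $Q$ values, so it remains to bound the sum of $1/(\alpha_{E_1}\alpha_{E_2})$ over the new columns $y$. These lie in a product of boxes and in a coset of $\Gamma=t\cO^F\times\cO^{[N]\setminus F}$.

Write the summand as $\phi_{\mathrm{fin}}\phi_\infty$, separating the finite and infinite places. The function $\phi_{\mathrm{fin}}$ is periodic modulo $\Gamma'=tM\cO^N\subseteq\Gamma$. The function $\phi_\infty$ changes by a factor $n^{O(1)}$ under translation by the standard fundamental parallelepiped of $\Gamma'$. On $F$ this parallelepiped has coordinates $O(nX_a)\leq X_{a+1}/n^2$. So the sum is at most
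\[ n^{O(1)}\,\overline{\phi_{\mathrm{fin}}}\;\overline{\phi_\infty}\;\vol(\cK)/\covol(\Gamma). \]
Here $\cK$ is an enlarged product of boxes with $\vol(\cK)/\covol(\Gamma)\leq Q^kn_{a+1}$, and the bars denote the means over the coset and over $\cK$.

The first mean is a product of local means. If $y$ is uniform on a coset of $t\cO_\nu^N$, then the coordinates of $Uy$ are independent and uniform on cosets of $t\cO_\nu$. Also $|\det M|_\nu\leq\alpha_{E,\nu}\leq1$. Hence
\[ \overline{\phi_{\mathrm{fin}}}\leq C\Big(\sum_{\fq\mid\det M}(\Nm\fq)^{1-|E_1|}\Big)^2. \]
This is $n^{O(1)}$ if $|E_1|=2$ and at most $C^n$ if $|E_1|=1$.

At an infinite place, any two coordinates of $Uy$ have joint density at most $n^{O(1)}$, because two rows of $U$ have a $2\times2$ minor of modulus at least $1/N$. The integral of $1/\max\{|x|_\nu,|\sigma_1|_\nu\}$ over $|x|_\nu\leq Q$ is $\tO(n)$. Thus $\overline{\phi_\infty}\leq n^{O(1)}$.
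\end{proof}

\begin{claim}\label{claim:two}
If $M=M_{j-2}$ is invertible, then it has at most $C^nn_j^2/H_1(M)$ singular extensions $M_j$.
\end{claim}
\begin{proof}
Let $N=m+j-2$. Let $Y=[y,y']\in\cO^{N\times2}$ be the two new columns above the corner, and let $\Sigma$ be the $2\times2$ Schur complement of $M$ in $M_j$. Then $\Sigma$ is singular, and $Y^TM^{-1}Y+\Sigma$ is integral and of norm at most $Q$.

Fix $\Sigma$. Integrality depends only on $Y$ modulo $M\cO^{N\times2}$. The bound on the norm persists, with a larger $Q$, under translation by the standard fundamental parallelepiped of this lattice. So, as before, the number of $Y$ is at most $C^nn_j^2\prod_\nu p_\nu$, where $p_\nu$ is the probability of the condition at $\nu$. At a finite place $Y$ is uniform in $\cO_\nu^{N\times2}$. At an infinite place we may take the rows of $Y$ to be independent and uniform in centred balls of $\F_\nu^2$, with radii in $[1,Q]$. These laws are invariant under $Y\mapsto Yg$ for isometries $g$. In bounding $p_\nu$ we may therefore assume that $\Sigma=\operatorname{diag}(\tau,0)$.

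Let $\nu$ be finite. Then $p_\nu=0$ unless $(\det M)\Sigma$ is integral at $\nu$. Given $y$, the probability that $y^TM^{-1}y'$ is integral equals $1/\max\{1,\|M^{-1}y\|_\nu\}$, whose mean is at most $(1+\operatorname{ord}_\nu\det M)|\sigma_1|_\nu$. Multiplying $y$ by a random unit preserves this quantity, and makes $y^TM^{-1}y+\tau$ integral with probability at most $C/\max\{1,|\tau|_\nu\}$. Therefore
\begin{equation}\label{eq:pnu}p_\nu\leq C_\nu\,|\sigma_1|_\nu/\max\{1,\|\Sigma\|_\nu\},\end{equation}
where $C_\nu=C(1+\operatorname{ord}_\nu\det M)$ if $\nu$ divides $\det M$, and $C_\nu=1$ otherwise.

Let $\nu$ be infinite. Dilate the set of admissible $Y$ by scalars of modulus in $[1,2]$ whose squares are $10Q/|\tau|$ apart. This gives $\max\{1,|\tau|_\nu\}/Q^{O(1)}$ disjoint sets, each of at least the original volume. They lie in the doubled region, and on all of them $|y^TM^{-1}y'|\leq4Q$. Some entry of $M^{-1}$, in position $(l,l')$ say, has modulus at least $1/(N|\sigma_1|)$. Enclose the region in a product of discs and integrate first over $y_l$ and $y'_{l'}$. We find that the last condition has probability at most $C^n|\sigma_1|_\nu$. So \eqref{eq:pnu} holds with $C_\nu=C^n$, and altogether $\prod_\nu C_\nu\leq C^n$.

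It remains to sum $\prod_\nu\max\{1,\|\Sigma\|_\nu\}^{-1}$ over the possible $\Sigma$. Group them according to the numbers $R_\nu=\max\{1,\|\Sigma\|_\nu\}$, rounded up to a power of $2$ at the infinite places. By the divisor bound there are at most $C^n$ groups. Fix one and let $R=\prod R_\nu\leq Q^n$. A non-zero $\Sigma$ has the form $\tau xx^T$ with $\tau\in\F^\times$ and $x\in\mathbf P^1(\F)$. Put $H(x)=\prod_\nu\|x\|_\nu$. Given $x$, the conditions $|\tau|_\nu\leq R_\nu/\|x\|_\nu^2$ leave $O(R/H(x)^2)$ choices of $\tau$ \cite[Chapter V]{Lang}, and none if $H(x)^2>R$. There are $O(T^2)$ points with $H(x)\leq T$ \cite{Sch}. So the group has $O(R\log2R)$ members, and it contributes $O(\log2R)=\tO(n)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:wide}]
There are at most $Q^kn_1\cdots n_\beta$ choices of $M_\beta$. Each has $H_{2\beta}(M_\beta)\geq H_\beta(M_0)$, since minors of $M_0$ are minors of $M_\beta$. Apply Claim~\ref{claim:one} with $i=2\beta-1,\ldots,1$, which brings us to $M_{3\beta-1}=M_{j-2}$, and then apply Claim~\ref{claim:two}. The number of matrices $M_j$ is at most $C^nn_1\cdots n_j/H_\beta(M_0)$.
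\end{proof}

\section{Boundary data I: linear algebra}\label{sec:boundary}

Principal submatrices of $A$ may be singular or badly conditioned. In this section we repair this by adding $b$ auxiliary rows and columns, and then define the boundary data.

\subsection{Regular matrices}
Call a singular value $\sigma$ \emph{small} if $|\sigma|_\nu<|w|_\nu$ at a finite place, or if it has modulus at most $n^{-3}$ at an infinite place. Call $A$ \emph{tame} if every principal submatrix has fewer than $n^{0.6}$ small singular values at every place.

Let $G$ be a set of $b$ new indices. For a principal submatrix $B$ indexed by $V\subseteq[n]$, and for $W\in\{0,1\}^{V\times G}$, put
\[ \bA=\begin{bmatrix}0&W^T\\W&B\end{bmatrix}. \]
A \emph{lift} of $y\in\F_\R^V$ is a vector $\hat y$ with $(\bA\hat y)_V=y$. We call $\bA$ \emph{regular} if every $y\in\cO^V$ has a lift with entries in $w^{-1}\cO$, and every $y\in\F_\R^V$ has a lift of norm at most $n^5|y|$.

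\begin{lemma}\label{lem:regular}
The matrix $A$ is tame with probability at least $1-\exp(-n^{1.1})$. If $B$ is a principal submatrix of a tame matrix and $W$ is uniform, then $\bA$ is regular with probability at least $1-e^{-cb}$.
\end{lemma}
\begin{proof}
Suppose $B$ has $g=\lceil n^{0.6}\rceil$ small singular values at $\nu$. By choosing a largest minor, we find a basis matrix $X$ of the corresponding subspace whose entries have absolute value at most $1$, with $X_I=\mathrm{Id}$ for some $I$. Suppose $B'$ agrees with $B$ outside $I\times I$ and has such a matrix $X'$ for the same $I$. Then $(B-B')_{I\times I}=X'^TBX-(B'X')^TX$, so no entry of $B-B'$ equals $\pm w$. Thus, given the entries outside $I\times I$, each entry inside must avoid one of $a_0,a_0+w$. This has probability at most $e^{-cg^2}$. We take a union bound over $B$, over $I$, and over the infinite places and the primes of norm at most $n^{O(n)}$. At larger primes only zero is a small singular value, and this case is covered by the infinite places.

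For the second statement, let $W_1$ consist of half of the columns of $W$, and fix an infinite place. By the Paley--Zygmund and Chernoff inequalities, $|W_1^Tx|\geq3$ with probability $1-e^{-cb}$ for each unit vector $x$. Using a $(1/n)$-net, we get $|W_1^Tx|\geq|x|$ on the span of the singular vectors with small singular values. On the orthogonal complement $|Bx|\geq n^{-3}|x|$. It follows that the least singular value of $[W_1,B]$ is at least $n^{-4}/4$.

In particular $[W_1,B]$ has a non-zero maximal minor, which has $O(n\log n)$ prime factors. At each of these primes the cokernel of $B$ is the sum of a module killed by $w$ and a module with fewer than $n^{0.6}$ generators. A random column leaves a given proper subspace over the residue field with probability at least $1/2$. So the other half of $W$ generates the second module, modulo the first, with probability $1-e^{-cb}$. Then $w$ kills the cokernel of $[W,B]$.
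\end{proof}

\subsection{Boundary data}
Let $\bA$ be regular, let $I\subseteq V$ and put $\rho=b+|I|$. Define
\[ \Lambda_I=\{x\in\F^{G\cup V}:(\bA x)_{V\setminus I}=0\},\qquad L_I=\{(x_{G\cup I},(\bA x)_{G\cup I}):x\in\Lambda_I\}. \]
We write points of $L_I$ as $(x,f)$. If $x\in\Lambda_I$ and $\hat y$ is a lift of $y_V$, then
\begin{equation}\label{eq:green}y\cdot x=\hat y\cdot\bA x+(y-\bA\hat y)_G\cdot x_G,\end{equation}
and the right-hand side depends only on the image of $x$ in $L_I$. So $\Lambda_I\to L_I$ is an isomorphism that distorts norms by a factor $n^{O(1)}$, and $\dim L_I=\rho$. Since $\bA$ is symmetric, $L_I$ is Lagrangian for the form $\omega((x,f),(x',f'))=x\cdot f'-f\cdot x'$. Setting coordinates of $f$ to zero, we see that $L_I$ determines $L_{I'}$ for all $I'\subseteq I$.

Let $u_I(y)$ be the functional on $L_I$ given by $x\mapsto y\cdot x$. Let $\LL_I$ be the lattice of restrictions to $L_I$ of linear forms with coefficients in $w^{-1}\cO$, with the quotient norm. It depends only on $L_I$. By \eqref{eq:green},
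\begin{equation}\label{eq:image}w\LL_I\subseteq u_I(\cO^{G\cup V})\subseteq\LL_I,\end{equation}
and both $u_I$ and a real right inverse of it have norm at most $n^{O(1)}$. We set
\[ u=u_\emptyset,\qquad\gamma_i=u(e_i),\qquad\fh=\fh(\bA)=\covol(\Lambda_\emptyset\cap\cO^{G\cup V}). \]

\begin{lemma}\label{lem:lattice}
Let $C_0$ be a large constant and let $X\geq n^{C_0}$ be an integer.
\begin{enumerate}
\item We have $\covol(\LL_I)=n^{O(\rho)}/\fh$ and $\fh\leq n^{O(n)}$. Deleting one index of $V$ changes $\fh$ by a factor $n^{O(1)}$, provided the result is regular. There are at most $n^{O(bn)}$ possible values of $L_\emptyset$.
\item At most $X^{O(\rho)}\fh$ points of $\LL_I$ have norm at most $X$.
\item Fix a $\Q$-basis of $\F$. If the coefficients of the entries of $y$ in this basis are independent and uniform in $\{0,\ldots,X-1\}$, then every atom of $u_I(y)$ is at most $n^{O(\rho)}/\fh$.
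\item If $y$ is uniform in $(\cO\cap\Bx(X))^{G\cup V}$ and $\gamma\in\LL_I$ has norm at most $Xn^{-C_0}$, then $\PP(u_I(y)=w\gamma)\geq X^{-O(\rho)}/\fh$.
\end{enumerate}
\end{lemma}
\begin{proof}
The space $\Lambda_I$ is the kernel of the functional $(\bA x)_i$ on $\Lambda_{I\cup\{i\}}$. This functional and a right inverse have norm at most $n^{O(1)}$, and it maps the integer points onto an ideal containing $w$. So the covolumes of the integer points of the two spaces differ by a factor $n^{O(1)}$. The same applies to the functional $x_i$ on $\Lambda_{\{i\}}$, whose kernel is the space $\Lambda_\emptyset$ of the matrix with $i$ deleted.

By \eqref{eq:green}, the integer points of $\Lambda_I$ have index at most $w^{D\rho}$ in those of $L_I$. So the latter have covolume $n^{O(\rho)}\fh$. The annihilator of $L_I$ is obtained from $L_I$ by a signed permutation of coordinates, and the formula for $\covol(\LL_I)$ follows.

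By \eqref{eq:image}, the kernel $\cR$ of $u_I$ on $\cO^{G\cup V}$ also has covolume $n^{O(\rho)}\fh$. The rows of $\bA$ indexed by $V\setminus I$ span it over $\F$. Thus $\fh\leq n^{O(n)}$, and $\cR$ has a fundamental domain of diameter $n^{O(1)}$. By Minkowski's second theorem, $L_\emptyset$ is spanned by vectors of $\Z^{2Db}$ whose norms have product at most $n^{O(n)}$. This proves (1).

Part (2) is a volume estimate, as $\LL_I$ is generated by vectors of norm $O(1)$.

For (3), use the given basis to define volumes. The kernel lattice still has the properties just stated. Add its fundamental domain, and a unit cube orthogonal to it, to each point of a fibre. The resulting sets are disjoint and lie in a cube of side $(1+O(1/n))X$.

For (4), reduce modulo $\cR$ to find a point of the fibre of norm at most $X/n^2$. The fibre then has at least $c\vol(\cK\cap\operatorname{span}\cR)/\covol(\cR)$ points in $\cK=\Bx(X)^{G\cup V}$. The central section of a symmetric convex body is the largest of its parallel sections, so this section has volume at least $X^{-O(\rho)}\vol(\cK)$.
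\end{proof}

The next lemma says that $\gamma_i$ is essentially all that is needed to add $i$ to the boundary. It also lets us imitate these indices inside any matrix with the same boundary data.

\begin{lemma}\label{lem:extend}
Let $K,J\subseteq V$ be disjoint and let $i\in V\setminus K$.
\begin{enumerate}
\item $L_{K\cup\{i\}}$ determines $(L_K,\gamma_i)$. Given $(L_K,\gamma_i)$, it has at most $n^{O(|K|+1)}$ possible values.
\item Let $\bA^0$ be regular with the same $L_K$ as $\bA$. Let the columns $(Y_l)_{l\in J}$ of $Y$ have entries in $w^{-1}\cO$ and satisfy $u^0_K(Y_l)=u_K(e_l)$. Then there is a symmetric matrix $T$ over $w^{-4}\cO$, of norm at most $n^{O(1)}(1+|Y|)^2$, such that $L_{K\cup J}(\bA)$ is the set of all
\[ (x_{G\cup K},\ f,\ Y^Tx-T\lambda,\ \lambda)\quad\text{with}\quad\bA^0x=f+Y\lambda,\quad f\in\F^{G\cup K},\quad\lambda\in\F^J. \]
Here the last two components are the coordinates indexed by $J$.
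\end{enumerate}
\end{lemma}
\begin{proof}
Let $L,L'$ be isotropic spaces of quadruples $(x,f,x_J,\lambda)$. Suppose that both project onto all $\lambda\in\F^J$, and that their parts with $\lambda=0$ are the same graph over $L_K$. If $p\in L$ and $p'\in L'$ have the same $\lambda$, then $p'-p$ is $\omega$-orthogonal to this graph. As $L_K$ is Lagrangian, $p'-p$ is a point of the graph plus a vector $(0,0,T\lambda,0)$. So $L'$ is the image of $L$ under the map $x_J\mapsto x_J+T\lambda$, and $T$ is symmetric by isotropy. Moreover $T_{ll'}=\omega(p',p)$ for any $p\in L$ with $\lambda=e_l$ and any $p'\in L'$ with $\lambda=e_{l'}$.

For (2), apply this to $L_{K\cup J}(\bA)$ and the displayed space with $T=0$. Choosing $p,p'$ from the two kinds of lifts bounds the denominators and the norm of $T$.

For (1), two candidates for $u_K(e_i)$ with the same $\gamma_i$ differ by a functional $\sum_{l\in K}c_lf_l$. Evaluating on lifts of $e_l$ gives $c_l\in w^{-2}\cO$ and $|c_l|\leq n^{O(1)}$. Given $u_K(e_i)$, the first paragraph leaves $n^{O(1)}$ choices.
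\end{proof}

\section{Boundary data II: an entropy inequality}\label{sec:entropy}

By Lemma~\ref{lem:lattice}, given $L_\emptyset$, each $\gamma_i$ takes at most $n^{O(b)}\fh$ values. We now show that it is nearly uniform on them, even after conditioning on a very unlikely event.

\begin{lemma}\label{lem:uniform}
Let $\cE$ be a set of tame matrices that is invariant under permutations of the indices, with $\PP(A\in\cE)=e^{-\Delta}\geq\exp(-n\log^2n)$. Condition $A$ on $\cE$, let $W$ be uniform and independent of $A$, and put $h=\E\log\fh(\bA)$. Then for disjoint $K,J\subset[n]$ of size at most $k$,
\[ \HH(\gamma_J\mid L_K,A_{K\times K})\geq|J|\big(h-\tO(k)\big). \]
\end{lemma}

Let $\bA_m$ be the restriction of $\bA$ to $G\cup[m]$. We consider $n-R\leq m\leq n$, where $R=\lceil k\log^4n\rceil$. All these matrices are regular except with probability $ne^{-cb}$. On an irregular matrix we set $u=0$ and $\fh=1$. Every random variable below takes $\exp(n^{O(1)})$ values, so this event changes our entropy inequalities by $o(1)$, and we do not mention it again.

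For the matrix $\bA_m$ define
\[ \Psi_m(i)=\HH(L_{[i]}),\qquad\eta_m(i)=\HH(\gamma_{i+1}\mid L_{[i]}). \]
By exchangeability $\eta_m(i)$ is non-increasing in $i$. Lemmas~\ref{lem:lattice} and~\ref{lem:extend} give $\E\log\fh(\bA_m)=h+\tO(k)$ and, for $i=O(k)$,
\begin{equation}\label{eq:incr}\eta_m(i)\leq h+\tO(k),\qquad\eta_m(i)\leq\Psi_m(i+1)-\Psi_m(i)\leq\eta_m(i)+\tO(k).\end{equation}

For $m<n$, let $y$ be column $m+1$ of $\bA$, restricted to $G\cup[m]$. The points of $L_{[i]\cup\{m+1\}}(\bA_{m+1})$ with $x_{m+1}=0$ determine $L_{[i]}(\bA_m)$. They also determine $u(y)$, since $f_{m+1}=y\cdot x$ for them. Hence $\Psi_{m+1}(i+1)\geq\Psi_m(i)+\HH(u(y)\mid L_{[i]})$, and so
\begin{equation}\label{eq:pivot}\Psi_{m+1}(i+1)-\Psi_m(i+1)\geq\HH(u(y)\mid L_{[i]})-\eta_m(i)-\tO(k).\end{equation}
Let $\delta_m$ be the mean relative entropy of $y_{[m]}$, given $\bA_m$, with respect to the product law. The chain rule gives $\sum_m\delta_m\leq\Delta$. Put $\ell=\lceil\sqrt n\rceil$.

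\subsection{Sums have more entropy}
\begin{lemma}\label{lem:growth}
For $2k\leq\kappa\leq3k$ we have
\[ \HH(u(y)\mid L_{[\kappa]})-\eta_m(\kappa)\geq\frac{h-\eta_m(\kappa)}{C\log^2n}-\mathrm{err}_m(\kappa), \]
where $\mathrm{err}_m(\kappa)=\tO\big(k+n\sqrt{\delta_m/\ell}\big)+\eta_m(\kappa)-\eta_m(\kappa+2\ell)$.
\end{lemma}

We use two inequalities that hold for arbitrarily dependent random variables in an abelian group:
\begin{align}
\HH(X-Z)&\leq\HH(X-Y)+\HH(Y-Z)-\HH(Y\mid X,Z),\label{eq:triangle}\\
\HH(X+X'-Y-Y')&\leq\HH(X-Y)+\HH(X'-Y')+\HH(Y+Y')-\HH(Y,Y'\mid X,X').\label{eq:sum}
\end{align}
For the first, note that $\HH(X-Y,Y-Z)\geq\HH(X-Z)+\HH(Y\mid X,Z)$. For the second, expand $\II(X+X';X+X'-Y-Y')\leq\II(X,X';X-Y,X'-Y')$.

\begin{proof}[Proof of Lemma~\ref{lem:growth}]
Let $\eps$ be a sufficiently large quantity of the form $\tO(k+n\sqrt{\delta_m/\ell})$.

\smallskip\noindent\emph{Step 1: Decoupling.}
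Let $\bar y$ be $y$ with coordinates $\kappa+1,\ldots,\kappa+\ell$ set to zero. Let $T=\lceil C\log n\rceil$. Take $DT^2$ copies of $\bar y$, including $\bar y$ itself, that are independent given $\bA_m$, and let $\mathbf u$ list their images under $u$. Then $\HH(\mathbf u\mid L_\emptyset)=\tO(n)$, and the indices above $\kappa+\ell$ are exchangeable.

For $i\geq\kappa+\ell$ put $\eta'(i)=\HH(\gamma_{i+1}\mid L_{[i]},\mathbf u)$. This is non-increasing, and
\[ \eta_m(i)-\eta'(i)\leq\HH(\mathbf u\mid L_{[i]})-\HH(\mathbf u\mid L_{[i+1]}). \]
Summing over $i$, we find $i\in[\kappa+\ell,\kappa+2\ell]$ with $\eta_m(i)-\eta'(i+3)\leq\tO(n/\ell)\leq\eps$. From now on all entropies are conditional on $L_{[i]}$. Write $\eta=\eta_m(i)$ and $g_l=\gamma_{i+l}$ for $l\in[4]$. Each $g_l$ has entropy $\eta$, and it has entropy at least $\eta-\eps$ given $\mathbf u$ and the other three.

\smallskip\noindent\emph{Step 2: Small doubling.}
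Write $v=u(\bar y)$. For $a,a'\in\cS$ let $v^{a,a'}$ be the value of $v$ when $y_{i+1},y_{i+2}$ are replaced by $a,a'$.

Reveal the coordinates of $y$ above $\kappa$ one at a time, given $\bA_m$ and the other coordinates. By exchangeability the successive relative entropies increase, and their sum is at most $\delta_m$. So all but the last $\ell$ are at most $\delta_m/\ell$. By Pinsker's inequality, up to an error $\sqrt{\delta_m/\ell}$ in total variation, $y_{i+1}$ and $y_{i+2}$ are independent copies of $\xi$ that are independent of $\bA_m$ and the rest of $\bar y$. The variables in this step take $n^{O(n)}$ values given $L_\emptyset$, so this error changes their entropies by at most $\eps$.

Consequently the average of $\HH(v^{a,a'})$, with $a,a'$ distributed as $\xi$, is at most $\HH(v)+\eps$. On the other hand, for all $a,a'$,
\[ \HH(v^{a,a'}\mid g_1,g_2,g_3)\geq\HH(v\mid g_1,g_2,g_3)-O(1)\geq\HH(v)-O(\eps). \]
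So for all $a,a'$, both $\HH(v^{a,a'})$ and $\HH(v^{a,a'}\mid g_1,g_2,g_3)$ equal $\HH(v)+O(\eps)$.

Given $\alpha,\alpha'\in\cS-\cS$, choose $a,a'\in\cS$ with $a+\alpha,a'+\alpha'\in\cS$. Apply \eqref{eq:triangle} with $Y=-v^{a,a'}$ to get
\begin{equation}\label{eq:doubling}\HH(\alpha g_1-\alpha'g_2)\leq\HH(v)+O(\eps)\leq\eta+d,\qquad\text{where }d:=\HH(v)-\eta+C\eps.\end{equation}
The case $(\alpha,\alpha')=(w,0)$ shows that $d\geq\eps$ if $C$ is large. Next apply \eqref{eq:triangle} with $Y=-\alpha g_1$, where $\alpha\neq0$ and $a+\alpha\in\cS$. This gives $\HH(v^{a,a'}-wg_3)\leq\eta+O(d)$. Averaging over $a,a'$, we obtain $\HH(v-wg_3)\leq\eta+O(d)$.

\smallskip\noindent\emph{Step 3: Sums and dilates.}
For a function $X$ of $(\mathbf u,g_1)$ put $\|X\|=\HH(X-wg_l)-\eta$, which is the same for $l=2,3,4$. We have shown that each entry $X$ of $\mathbf u$ has $\|X\|=O(d)$. By \eqref{eq:sum} and \eqref{eq:doubling},
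\[ \HH(X+X'-wg_2-wg_3)\leq\eta+\|X\|+\|X'\|+O(d). \]
Taking $X=wg_1$ and $X'=0$ gives $\HH(g_1-g_2-g_3)\leq\eta+O(d)$. So \eqref{eq:triangle}, with $Y=w(g_2+g_3)$ and $Z=wg_4$, yields
\begin{equation}\label{eq:add}\|X+X'\|\leq\|X\|+\|X'\|+O(d).\end{equation}
Let $\theta$ be $2$ or a non-zero element of $(\cS-\cS)/w$. Then $\|\theta wg_1\|=O(d)$, by \eqref{eq:add} or \eqref{eq:doubling}. If $X$ is a function of $\mathbf u$, then \eqref{eq:triangle} with $Y=\theta wg_1$ gives
\begin{equation}\label{eq:dilate}\|\theta X\|\leq\|X\|+O(d).\end{equation}

\smallskip\noindent\emph{Step 4: Filling a box.}
By Fact~\ref{fact:normal}, $\F$ has a basis $\theta_1,\ldots,\theta_D$ consisting of monomials in $(\cS-\cS)/w$. Label the copies of $\bar y$ by triples and set
\[ y^*=\sum_{l=1}^D\sum_{t=0}^{T-1}2^t\theta_l\sum_{t'=1}^T\bar y^{(l,t,t')}. \]
Horner's rule builds $u(y^*)$ with $O(T^2)$ applications of \eqref{eq:add} and \eqref{eq:dilate}. Therefore
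\[ \HH(u(y^*))\leq\HH(u(y^*)-wg_2)+\eps\leq\eta+O(d\log^2n). \]

For a lower bound, fix $\bA_m$ and suppose first that the copies have the product law. Each entry is, with constant probability, $a_0$ plus $w$ times a fair bit. For each coordinate and each $(l,t)$, keep one such bit if there is one, and condition on everything else. If no bit were missing, then $y^*$ would be a translate of the vector in Lemma~\ref{lem:lattice}(3) for the basis $(w\theta_l)$. Each missing bit at most doubles the largest atom. The coordinates in $G$ and the zeroed coordinates account for $\tO(b)$ missing bits. Each other bit is missing independently with probability at most $n^{-2}$. So every atom of $u(y^*)$ is at most $e^{\tO(b)}/\fh(\bA_m)$.

The true law of the copies has mean relative entropy at most $DT^2\delta_m\leq\eps$ with respect to the product law, since $\delta_m=O(n)$. By data processing, $\HH(u(y^*)\mid\bA_m)\geq h-O(\eps)$.

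Thus $h-\eta_m(\kappa)\leq h-\eta\leq Cd\log^2n$. Finally, $v$ is determined by $u(y)$, $L_{[i]}$ and the $\ell$ zeroed entries. So $\HH(v)$ exceeds the entropy of $u(y)$ given only $L_{[\kappa]}$ by at most $O(\ell)$. As $\eta\geq\eta_m(\kappa+2\ell)$, the lemma follows.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:uniform}}
We have $\sum_m\sqrt{\delta_m}\leq\sqrt{R\Delta}$ and $\sum_\kappa(\eta_m(\kappa)-\eta_m(\kappa+2\ell))=\tO(\ell n)$. So some $\kappa\in[2k,3k]$ has $\sum_m\mathrm{err}_m(\kappa)=\tO(k^2)$. Put $\Phi_m=(\kappa+1)h-\Psi_m(\kappa+1)$. By \eqref{eq:incr} and monotonicity, $h-\eta_m(\kappa)\geq\Phi_m/(\kappa+1)$. Hence \eqref{eq:pivot} and Lemma~\ref{lem:growth} give
\[ \Phi_{m+1}\leq\Big(1-\frac1{C(\kappa+1)\log^2n}\Big)\Phi_m+\mathrm{err}_m(\kappa)+\tO(k). \]
Since $\Phi_{n-R}\leq n^2$, we conclude that $\Phi_n\leq\tO(k^2)$.

On the other hand $\Psi_n(0)=\tO(bn)\leq k^2$ by Lemma~\ref{lem:lattice}, so $\Psi_n(k)\leq kh+\tO(k^2)$. Using \eqref{eq:incr} once more,
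\[ \HH(\gamma_{k+1},\ldots,\gamma_{\kappa+1}\mid L_{[k]})\geq\sum_{i=k}^\kappa\eta_n(i)\geq(\kappa+1-k)h-\tO(k^2). \]
Conditioning on $A_{[k]\times[k]}$ costs a further $O(k^2)$. These $\gamma_i$ remain exchangeable, so any $|J|$ of them carry at least a proportion $|J|/(\kappa+1-k)$ of the entropy. We may assume that $K\subseteq[k]$, and the lemma follows.\qed

\section{Null vectors of large height}\label{sec:unstructured}

\begin{lemma}\label{lem:unstructured}
With probability at least $1-(C/\sqrt n)^{Dn}$, the kernel of $A$ is not a line spanned by a vector that has a dissociated set of at least $n^{1/3}$ coordinates.
\end{lemma}

\subsection{Resampling}
Call an $n\times j$ matrix $z$ over $\cS-\cS$ \emph{admissible} if its columns $z_a$ are non-zero and have disjoint supports of total size at most $k$. Choose a \emph{pivot} $p_a$ in the support of each $z_a$. The vectors
\begin{equation}\label{eq:basis}e_i-\sum_a(z_{ia}/z_{p_aa})\,e_{p_a}\qquad(i\text{ not a pivot})\end{equation}
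form a basis of $\ker z^T$. Fix a sufficiently divisible positive integer $t$, and let $M_z(A)$ be the matrix of the form $tA$ in this basis. Given the pivot rows of $A$, it has the form considered in Lemma~\ref{lem:height}. There are $e^{o(n)}$ choices of $z$ and its pivots. So, except with probability $\exp(-n\log^2n)$, the matrix $A$ is tame and
\begin{equation}\label{eq:allz}H_\beta(M_z(A))\geq(c\sqrt n)^{Dn}\quad\text{for all admissible $z$ and all choices of pivots.}\end{equation}

Let $\cE$ be the set of tame matrices that satisfy \eqref{eq:allz} and whose kernel is a line as in the lemma. Write $\PP(A\in\cE)=e^{-\Delta}$. We may assume that $\Delta\leq n\log^2n$, and we adopt the setting of Lemma~\ref{lem:uniform}.

Fix disjoint sets $K_1,\ldots,K_j\subset[n]$ of size $\lfloor k/j\rfloor$, and indices $i_a\in K_a$. Let $J=\{i_1,\ldots,i_j\}$ and $K=\bigcup_aK_a\setminus J$. Let $\cP$ be the set of off-diagonal positions in the blocks $K_a\times K_a$. Obtain $\tA\in\cE$ from $A$ by resampling the entries in $\cP$ from their conditional law given the other entries. Then
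\[ Z:=\tA-A=Z_0+zE^T+Ez^T, \]
where $E=[e_{i_1},\ldots,e_{i_j}]$, the matrix $Z_0$ is supported on $K\times K$, and $z_a$ is supported on $K_a\setminus\{i_a\}$. By the chain rule, the mean relative entropy of $\tA_\cP$ given $\bA$, with respect to the product law, is at most $\Delta$. In particular
\begin{equation}\label{eq:info}\II(\bA;\tA_\cP)\leq\Delta.\end{equation}
Let $v$ span $\ker\tA$. Call the outcome \emph{good} if $z_a\cdot v\neq0$ for all $a$.

\begin{claim}\label{claim:good}
The outcome is good with probability at least $1-n^{-0.1}$.
\end{claim}
\begin{proof}
By exchangeability and Chebyshev's inequality, $K_a\setminus\{i_a\}$ contains a dissociated set for $v$ of size at least $n^{0.22}$, except with probability $O(n^{-0.2})$. If the entries $A_{i_ai}$ with $i\in K_a\setminus\{i_a\}$ had the product law given $\tA$, then \eqref{eq:D2} would bound $\PP(z_a\cdot v=0)$ by $\exp(-cn^{0.22})$. The pair $(A,\tA)$ is symmetric, so Shearer's inequality and exchangeability show that their true law has mean relative entropy at most $2\Delta/|K_a|=\tO(n^{0.1})$. The true probability is therefore $\tO(n^{0.1-0.22})$. Now sum over $a$.
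\end{proof}

For $P\in GL_j(\Z)$ put $z'=zP$ and $V_a=\{x\in\F^n:z'_l\cdot x=0\text{ for all }l>a\}$. Thus $V_0=\ker z^T$ and $V_j=\F^n$.

\begin{claim}\label{claim:flag}
There is a fixed family of at most $j^{2j}$ matrices $P$, with the entries of $P^{\pm1}$ bounded by $2^j$, with the following property. For every good outcome, some $P$ in the family makes the form $\tA$ non-degenerate on each of $V_\beta,\ldots,V_{j-1}$.
\end{claim}
\begin{proof}
Start with $z'=z$. The space $V_{j-1}$ is a complement to $\ker\tA$, so the form is non-degenerate there. Suppose it is non-degenerate on $V_a$, where $a>\beta$, and restrict the inverse form to the span of the functionals $z'_1,\ldots,z'_a$. Its nullity is that of $\tA$ on $V_0$, which is at most $\beta$ by \eqref{eq:allz}. So it is non-zero on some $z'_l$ or $z'_l+z'_{l'}$. Make this functional the new $z'_a$, by an elementary operation and a swap. The form is then non-degenerate on $V_{a-1}$.
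\end{proof}

\subsection{Counting the good values}
Write $\cD=(L_K,A_{K\times K})$. By Lemma~\ref{lem:lattice}(1), $\cD$ determines $\fh$ up to a factor $n^{O(b)}$.

\begin{claim}\label{claim:count}
Given $(\cD,Z)$, the good outcomes produce at most $(C/\sqrt n)^{Dn}\fh^j$ values of $\gamma_J$.
\end{claim}
\begin{proof}
We may fix $P$ and assume that $z$ is admissible. Fix one outcome $\bA^0$ with the given $(\cD,Z)$, and let $\bA$ be any good outcome with these data to which $P$ applies. Let $y$ be a matrix with columns $y_a\in(\cO\cap\Bx(X_a))^{G\cup[n]}$, and put $Y=w^{-1}yP^T$. Suppose that
\begin{equation}\label{eq:fibre}u^0_K(Y_a)=u_K(e_{i_a})\quad\text{for all }a.\end{equation}
By Lemma~\ref{lem:lattice}(4), a uniformly random $y$ satisfies \eqref{eq:fibre} with probability at least $Q^{-k}\fh^{-j}$. Different values of $\gamma_J$ give disjoint sets of $y$. So it suffices to show that all these $y$ lie in the exceptional event of Lemma~\ref{lem:wide}.

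Take $T$ from Lemma~\ref{lem:extend}(2). Restricting $Y$ to the rows in $[n]$, set
\[ M=A^0+Z_0+Yz^T+zY^T+zTz^T. \]
We claim that $M$ and $\tA$ have the same nullity on each $V_a$. Let $N_a$ be the span of the $z'_l$ with $l>a$. The radical of $\tA$ on $V_a$ consists of those $x\perp N_a$ with $\tA x\in N_a$. Extending $x$ by zero on $G$ identifies it with the set of $(x,f,x_J,\lambda)\in L_{K\cup J}(\bA)$ such that
\[ x_G=0,\qquad x_K\perp N_a,\qquad\lambda=-z^Tx_K,\qquad f_K+Z_0x_K+zx_J\in N_a. \]
The parametrization in Lemma~\ref{lem:extend}(2) is injective, by \eqref{eq:green}. Substituting it turns these conditions into $x_G=0$, $x\perp N_a$ and $Mx\in N_a$, as claimed. Thus $M$ is singular, but is non-degenerate on $V_\beta,\ldots,V_{j-1}$.

Complete \eqref{eq:basis} to a basis of $\F^n$ with vectors $x_1,\ldots,x_j$ that are supported on the pivots and dual to $z'_1,\ldots,z'_j$. Let $M_j$ be the matrix of $tM$ in this basis. Its entries lie in $\cO$ and have norm at most $Q$, and its leading blocks are the restrictions to the spaces $V_a$. On $V_0$ the forms $M$ and $A^0+Z$ agree. So $M_0=M_z(A^0+Z)$ does not depend on $y$, and it satisfies \eqref{eq:allz} because $A^0+Z\in\cE$. Finally, for $i\notin K$,
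\[ t\,e_i^TMx_a=t(A^0x_a)_i+(t/w)\,y_{ia}. \]
So Lemma~\ref{lem:wide} applies with $F=[n]\setminus K$ and with $t/w$ in place of $t$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:unstructured}]
The matrix $Z$ is determined by $\cD$, $\tA_\cP$ and at most $k$ further entries of $A$. So Lemma~\ref{lem:uniform} and \eqref{eq:info} give
\[ \HH(\gamma_J\mid\cD,Z)\geq jh-\Delta-\tO(k). \]
Given $\cD$, there are at most $(n^{O(b)}\fh)^j$ values of $\gamma_J$ in all. Hence Claims~\ref{claim:good} and~\ref{claim:count} give
\[ \HH(\gamma_J\mid\cD,Z)\leq jh-(1-n^{-0.1})\tfrac D2n\log n+O(n). \]
Therefore $\Delta\geq\frac D2n\log n-O(n)$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:support}]
Suppose first that the values of $\xi$ are algebraic. We use Fact~\ref{fact:normal}, and may take $n$ large. By Theorem~\ref{thm:LYY} we may assume that $A$ has corank at most $\beta$. Apply Lemma~\ref{lem:unstructured} to all principal submatrices of order at least $n-\beta$. The total failure probability is at most $(C/\sqrt n)^{Dn}$.

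Choose an invertible principal submatrix $A_{I\times I}$ whose order is the rank of $A$. For $i\notin I$, the principal submatrix on $I\cup\{i\}$ has corank one. The null vectors of these submatrices, extended by zero, form a basis of $\ker A$. None of them has a dissociated set of size $n^{1/3}$. So by \eqref{eq:D1} and Cramer's rule, each is proportional to a vector of $\cO^n$ of norm $n^{O(n^{1/3})}$. Some combination of these vectors with coefficients in $[n+1]$ has $s(A)$ non-zero coordinates. Lemma~\ref{lem:structured} now gives
\begin{equation}\label{eq:alg}\PP(s(A)\geq s)\leq(C_1s^{-r/2})^ne^{o(n)}+(C/\sqrt n)^{Dn}.\end{equation}
As $D\geq r$, this proves \eqref{eq:support} for all $s\leq n$.

Now let $\xi$ be arbitrary and fix $s$. Let $\mathcal V$ be the $\Q$-span of the monomials of degree at most $s$ in $\cS$. We construct a ring homomorphism $\varphi$ from $\Q[\cS]$ to the real algebraic numbers that is injective on $\mathcal V$. Choose a transcendence basis $x=(x_1,\ldots,x_d)$ of $\Q(\cS)$, a primitive element $\theta$ integral over $\Q[x]$, and a non-zero $g\in\Q[x]$ with $\cS\subset\Q[x,1/g][\theta]$. The norms to $\Q(x)$ of the non-zero elements of $\mathcal V$ are non-zero polynomials of bounded degree, divided by a fixed power of $g$. Choose $x'$ close to $x$ with $x'_i\in\Q+2^{1/p_i}$, for large distinct primes $p_i$. Then neither $g$ nor any of these polynomials vanishes at $x'$. Since $\theta$ is a simple real root of its minimal polynomial, that polynomial still has a real root $\theta'$ at $x'$. Let $\varphi$ send $(x,\theta)$ to $(x',\theta')$. Every element divides its norm, so $\varphi$ is injective on $\mathcal V$.

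Suppose that $s(\varphi(A))<s$. Then $\ker\varphi(A)$ is supported on a set $I$ with $|I|<s$. Minors of order at most $s$ lie in $\mathcal V$, so the columns indexed by $I$ have the same rank in $A$ as in $\varphi(A)$. Since the corank of $A$ is at most that of $\varphi(A)$, it follows that $\ker A$ is also supported on $I$. We may therefore apply \eqref{eq:alg} to $\varphi(A)$, which has the same $r$ and $C_1$. For fixed $s$ and large $n$, this gives \eqref{eq:support} with $C=2C_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\cS^+$ be the set of values of $\xi$ and $\zeta$. Let $\cF_n$ be the finite family of subspaces $X^\perp\subseteq\R^n$, where $X\subseteq(\cS^+)^n$ is non-empty. It contains $\{0\}$ and $\ker A$. A subspace of $\R^t\times\{0\}$ belongs to $\cF_n$ if and only if it belongs to $\cF_t$. To see this, restrict the vectors of $X$ to $[t]$, or extend them in all possible ways.

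Define integers $\mu(V)$ recursively by
\[ \sum_{U\in\cF_n,\ U\subseteq V}\mu(U)=\mathbf 1(V\neq\{0\}). \]
By the previous remark, $\mu(V)$ does not depend on $n$. Let $\cF_t^*$ consist of the members of $\cF_t$ whose support is all of $[t]$. For $V\in\cF_t^*$ put $c_V=\PP(A_tV=0)$ and $\rho_V=\PP((\xi_1,\ldots,\xi_t)\perp V)$, so that $\PP(V\subseteq\ker A)=c_V\rho_V^{n-t}$.

Sum $\mu(V)$ over the $V\subseteq\ker A$ whose support has size less than $s$. The result is $\mathbf 1(\det A=0)$ if $s(A)<s$, and it is always $O_s(n^s)$. By Theorem~\ref{thm:support},
\[ \PP(\det(A)=0)=\sum_{1\leq t<s}\binom nt\sum_{V\in\cF_t^*}\mu(V)c_V\rho_V^{n-t}+O_s\big(n^s(Cs^{-r/2})^n\big). \]
We have $\rho_V<1$, and $\rho_V=O(t^{-1/2})$ by the Littlewood--Offord inequality. For even $t$, the smallest member of $\cF_t$ containing $(1,-1,\ldots,1,-1)$ has $\rho_V>0$. So the positive values of $\rho_V$ form a sequence $\lambda_1>\lambda_2>\cdots$ tending to $0$, and each is attained finitely often. Put
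\begin{equation}\label{eq:Pi}P_i(n)=\sum_{t\geq1}\ \sum_{V\in\cF_t^*:\ \rho_V=\lambda_i}\mu(V)\,c_V\,\lambda_i^{-t}\binom nt.\end{equation}
The theorem follows on taking $s$ large in terms of $m$.
\end{proof}

Replacing $\mathbf 1(V\neq\{0\})$ by $\mathbf 1(\dim V\geq l)$ gives the same kind of expansion for the probability that the corank is at least $l$, for any fixed $l$.

\begin{proof}[Proof of Corollary~\ref{cor:lead}]
Every line in $\cF_n$ has $\mu=1$, and $t=1$ gives the first term. For $t=2$, the whole plane has $\rho_V=\PP(\xi=0)^2<q$. The line through $(1,-\lambda)$ has $\rho_V=\PP(\xi_1=\lambda\xi_2)\leq q$ by Cauchy--Schwarz. Equality holds exactly when $\lambda\xi$ has the law of $\xi$, and these lines give the second term. For $t\geq3$, H\"older's inequality gives $\rho_V\leq\int|\widehat\xi|^3<\int|\widehat\xi|^2=q$, where the integrals are over the torus dual to the group generated by $\cS$. Since the $\lambda_i$ accumulate only at $0$, the remaining terms are $O((q-\eps)^n)$.
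\end{proof}

\end{document}
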